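\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\dc}{\partial_c}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\ab}{\overline{a}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks[3]

\title[Soliton resolution for the Kawahara equation]{Soliton resolution for small solutions to the Kawahara equation}
\author{Claude}
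\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Kawahara equation, a non-integrable fifth-order KdV equation with quadratic nonlinearity.
We prove that every finite-energy solution of small mass splits into solitary waves and a remainder which tends to zero uniformly on the whole line.
The data need not be localized or close to a sum of solitary waves.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions to the Kawahara equation
\begin{equation} \label{Kaw}
\dt u + \dx^3 u - \dx^5 u + \dx (u^2) = 0, \quad u(0,x) = u_0(x),
\end{equation}
on $\R \times \R$.
It models long capillary-gravity waves with Bond number slightly above $\frac13$ (see \cite{Kaw72}).
No inverse scattering transform is available for it.
The mass $\| u \|_{L^2}^2$ and the energy
\[
E(u) = \int_{\R} \Big( \frac12 u_x^2 + \frac12 u_{xx}^2 - \frac13 u^3 \Big) dx
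\]
are conserved.
The Cauchy problem is globally well-posed in $H^s(\R)$ for $s \ge 0$ (see \cite{CDT06, CLMW09}), and $H^2$ solutions are bounded in $H^2$.

For KdV-type equations with cubic nonlinearity, the asymptotics of small localized solutions can be found without integrability.
This was done by Hayashi and Naumkin \cite{HN99} and Harrop-Griffiths \cite{HG16} for the modified KdV equation, and by Okamoto \cite{Oka} for a fifth-order equation.
In these results the solution decays at the linear rate.
A quadratic nonlinearity destroys this property.
Indeed, \eqref{Kaw} has solitary waves $Q_c(x-ct)$ for all small $c>0$, and $\| Q_c \|_{L^2}^2 \sim c^{3/2}$ (see \cite{AT92} and Lemma \ref{lem:Q}).
Kabakouala and Molinet \cite{KM18} showed that the slow waves are orbitally stable.
Linear decay was proved on a finite time scale by Ifrim, Koch, and Tataru \cite{IKT} for the KdV equation, and by Lee \cite{Lee} for the equation with pure fifth-order dispersion.
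Decay in regions of size about $t^{1/2}$ was obtained for third-order equations by Mu\~noz and Ponce \cite{MP19}, assuming a uniform $L^1$ bound.

The soliton resolution conjecture predicts what happens afterwards: the solution should separate into solitary waves and decaying radiation.
This is known for integrable models such as the KdV equation \cite{ES83, DVZ94} and the Benjamin-Ono equation \cite{GGM}.
Outside the integrable class, it is known for some wave equations (for example \cite{DKM13}).
For non-integrable KdV-type equations, the results we know of concern solutions near solitary waves or their well-separated sums \cite{PW94, MM01, MMT02}, or, in the $L^2$-critical case, masses up to slightly above that of one soliton \cite{crit}.
For \eqref{Kaw}, smallness of the mass does not bound the number of solitary waves or the ratios of their sizes, and it does not exclude collisions.

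Our main result is soliton resolution for all small solutions to \eqref{Kaw}.

\begin{thm} \label{thm}
There exists $m_0>0$ with the following property.
Let $u_0 \in H^2(\R)$ satisfy $\| u_0 \|_{L^2} \le m_0$, and let $u$ solve \eqref{Kaw}.
Then there exist $N \in \N_0 \cup \{ \infty \}$, a nonincreasing sequence of $N$ speeds $c_j>0$, and $C^1$ functions $y_j(t)$, defined for large $t$, such that
\[
\sum_j \| Q_{c_j} \|_{L^2}^2 \le \| u_0 \|_{L^2}^2, \quad
\lim_{t \to \infty} \dot y_j(t) = c_j, \quad
\lim_{t \to \infty} (y_j(t) - y_{j+1}(t)) = \infty,
\]
and such that the remainders
\[
u_J(t,x) := u(t,x) - \sum_{j=1}^J Q_{c_j}(x-y_j(t))
\]
satisfy, for every $\beta>0$,
\begin{equation} \label{resolution}
\lim_{J \to N} \limsup_{t \to \infty} \Big( \| u_J(t) \|_{W^{1,\infty}(\R)} + \| u_J(t) \|_{H^1(x>\beta t)} \Big) = 0.
\end{equation}
If $N$ is finite, the outer limit means that $J=N$.
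\end{thm}

Several comments are in order.
The same holds as $t \to -\infty$, by the symmetry $(t,x) \mapsto (-t,-x)$.
If $E(u_0)<0$, then $\int u^3 dx$ cannot tend to zero, so $N \ge 1$.
By scaling, the theorem applies to $\dt u + \dx^3 u - \eps^2 \dx^5 u + \dx(u^2)=0$ whenever $\eps^{3/2} \| u_0 \|_{L^2} \le m_0$.
In this form it covers data of any size, provided that the fifth-order dispersion is weak.
We do not obtain a rate of decay or the asymptotic profile of the radiation, and we do not treat the opposite sign of $\dx^5$.

The radiation is controlled by the following result.

\begin{thm} \label{thm2}
Under the assumptions of Theorem \ref{thm},
\[
\lim_{\beta \to +0} \limsup_{t \to \infty} \sup_{x \le \beta t} |u(t,x)| = 0.
\]
\end{thm}

This is not a perturbation of a statement about the KdV equation, because waves of frequency $|\xi| \gtrsim 1$ feel the fifth-order term at leading order, however small they are.

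The proof is organized as follows.
In \S \ref{S:sol}, we collect the properties of solitary waves, including a linear estimate derived from Pego and Weinstein \cite{PW94}.

In \S \ref{S:energy}, we show that for each speed $s \le 0$, a suitable combination of energy and mass can cross a line of speed $s$ essentially in one direction only.
Comparing the velocities of energy and mass is an idea of Tao \cite{Tao07}, who treated defocusing generalized KdV equations.
Here the flux has an indefinite cubic part, and its positivity rests on the inequality in Lemma \ref{lem:key}.

In \S \ref{S:decay}, we deduce Theorem \ref{thm2}.
We then recall the monotonicity of mass of Martel and Merle \cite{MM01}, and define a scale-invariant position for the front of a solution.

In \S \ref{S:KdV}, we rescale at the shortest scale on which the front moves faster than a self-similar front.
As the mass tends to zero, we obtain KdV solutions which may have infinite mass and may grow to the left.
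We prove that an extremal one is a soliton.
The scheme of compactness and rigidity goes back to \cite{MM01}.
The weighted estimate for the Miura variable is in the spirit of \cite{MV03, BK15}.

In \S \ref{S:mod}, we prove that a leading solitary wave cannot be slowed down by what follows it.
The reason is the identity $\dot c \approx \int Q' v^2 dx$ for the perturbation $v$, in which everything far to the left contributes with a positive sign.
As in Mizumachi and Tzvetkov \cite{MT14}, we combine exponential weights with a virial estimate.
In \S \ref{S:proof}, we extract the solitary waves one at a time.

We close this section with notation.
We write $X \lesssim Y$ for $X \le CY$, and $X \sim Y$ if also $Y \lesssim X$.
We set $\N_0 = \N \cup \{0\}$, $\lr{x} = (1+x^2)^{1/2}$, and $x_\pm = \max(\pm x,0)$.
The norm and inner product of $L^2(\R)$ are $\| \cdot \|$ and $\lr{\cdot,\cdot}$.
We also use
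\[
\mu_u(t,x) := \int_x^\infty u(t,\xi)^2 d\xi, \quad
\| f \|_Y^2 := \int_\R \min(1,e^{x/20}) f(x)^2 dx.
\]
The dilation $u \mapsto \eps^{-2} u(\eps^{-3}t, \eps^{-1}x)$ takes \eqref{Kaw} to the case $F=0$ of
\begin{equation} \label{Keps}
\dt u = \dx (L_\eps u - u^2) + F, \quad L_\eps := -\dx^2 + \eps^2 \dx^4.
\end{equation}
We always have $0 \le \eps \le 1$.
For a smooth weight $\varphi$, solutions to \eqref{Keps} satisfy
\begin{equation} \label{mass}
\begin{aligned}
\frac{d}{dt} \int \varphi u^2 = \int \Big\{ & (\varphi_t + \dx^3 \varphi - \eps^2 \dx^5 \varphi) u^2 - (3 \varphi_x - 5 \eps^2 \dx^3 \varphi) u_x^2 \\
& - 5 \eps^2 \varphi_x u_{xx}^2 + \frac43 \varphi_x u^3 + 2 \varphi u F \Big\}.
\end{aligned}
\end{equation}
The $L^2$ estimate for differences shows that distributional solutions to \eqref{Kaw} in $L^\infty_t H^2_x$ are unique.
Thus local limits of solutions bounded in $H^2$ are again $H^2$ solutions.

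\section{Solitary waves} \label{S:sol}

\begin{lem} \label{lem:Q}
There exists $c_0>0$ such that, for $c>0$ and $\eps^2 c \le c_0$, the equation $(L_\eps+c)Q=Q^2$ has a positive even solution $Q=Q_{\eps,c}$ with
\[
Q_{\eps,c}(x) = c Q_{\eps \sqrt c,1}(\sqrt c x), \quad Q_{0,1}(x) = \tfrac32 \sech^2 \tfrac x2.
\]
Let $\kappa$ be the smallest positive root of $\kappa^2-\eps^2\kappa^4=c$.
Uniformly for $(\eps,c)$ near $(0,1)$,
\begin{gather*}
Q \sim e^{-\kappa|x|}, \quad |\dx^j Q| \lesssim_j Q, \quad |\dx^j \dc Q| \lesssim_j \lr{x} Q, \\
Q' = \kappa Q + O(e^{3x/2}) \quad \text{for } x<0.
\end{gather*}
There, $\dx^j Q$ and $\dx^j \dc Q$ are continuous in $(\eps,c)$ and uniformly Lipschitz in $c$ for the norm $\| e^{3|x|/4} \cdot \|_{L^\infty}$.
\end{lem}

The waves in Theorem \ref{thm} are $Q_c := Q_{1,c}$.

\begin{proof}
We have $L_\eps+c = (\kappa^2-\dx^2)(c\kappa^{-2}-\eps^2\dx^2)$.
Hence its Green function is $G = (2\kappa)^{-1} e^{-\kappa|\cdot|} * g$, where $g$ is a positive approximate identity decaying at a rate $\sim \eps^{-1}$.
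We apply the implicit function theorem to $Q=G*Q^2$ in the space of even continuous functions with the above norm.
At $(\eps,c)=(0,1)$, the linearization is a compact perturbation of the identity.
It is injective, since the kernel of $L_0+1-2Q_{0,1}$ is spanned by the odd function $Q_{0,1}'$.
This gives $Q$, and $g*Q^2 \lesssim e^{-3|x|/2}$.
The assertions now follow from $Q=G*Q^2$, $\dx^{j+1}Q = G'*\dx^j(Q^2)$, and $\dc Q = G*(2Q\dc Q-Q)$.
Other values of $c$ are obtained by scaling.
\end{proof}

Set $\vr = \frac{11}{20}$, so that $\frac12<\vr<\frac1{\sqrt3}$.
With $Q=Q_{\eps,1}$, define
\[
\Ac_\eps := e^{\vr x} \dx (L_\eps+1-2Q) e^{-\vr x}, \quad
\Nc_\eps := \operatorname{span} \{ e^{\vr x} Q', e^{\vr x} \dc Q \}.
\]
Then $\Ac_\eps^2$ vanishes on $\Nc_\eps$.
We use the following theorem of Pego and Weinstein \cite{PW94}, valid for $0<\vr<\frac1{\sqrt3}$.
The point $0$ is an isolated eigenvalue of $\Ac_0$ on $L^2(\R)$, its spectral projection $\Pi_0$ has range $\Nc_0$, and $\| e^{t\Ac_0}(1-\Pi_0) \|_{L^2 \to L^2}$ decays exponentially.

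\begin{lem} \label{lem:lin}
Let $\eps$ be small and $I=[t_0,t_1]$.
If $\dt z - \Ac_\eps z - f$ takes values in $\Nc_\eps$, then
\[
\| \dist_{L^2}(z,\Nc_\eps) \|_{L^2(I)} \lesssim \| z(t_0) \| + \| (1+L_\eps)^{-1} f \|_{L^2(I;L^2)}
\]
uniformly in $\eps$ and $I$.
\end{lem}

\begin{proof}
The symbol of the constant coefficient part of $\Ac_\eps$ has real part at most $-C^{-1}(1+\xi^2+\eps^2\xi^4)$.
Its semigroup is therefore $O(t^{-1/2})$ from $H^{-1}$ to $L^2$, and converges in this norm as $\eps \to 0$ for each $t>0$.
By Duhamel's formula, $e^{t\Ac_\eps}$ obeys the same bound for bounded $t$, and $e^{t\Ac_\eps} \to e^{t\Ac_0}$ in operator norm on $L^2$.

Fix $T$ so that the spectrum of $e^{T\Ac_0}$ lies in $\{1\} \cup \{ |\zeta|<\frac14 \}$.
For small $\eps$, the Riesz projection $\Pi_\eps$ of $e^{T\Ac_\eps}$ for $|\zeta|>\frac12$ has rank two.
Its range contains $\Nc_\eps$, and so equals it.
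Integrating the resolvent over $|\zeta|=\frac12$, we obtain
\begin{equation} \label{semigroup}
\| e^{t\Ac_\eps}(1-\Pi_\eps) \|_{H^{-j} \to L^2} \lesssim t^{-j/2} e^{-t/C} \quad (j=0,1).
\end{equation}
Let $z^0$ solve the constant coefficient equation with forcing $f$ and zero data.
By the Fourier transform, $\| z^0 \|_{L^2L^2} \lesssim \| (1+L_\eps)^{-1} f \|_{L^2L^2}$.
Modulo $\Nc_\eps$, the forcing for $z-z^0$ is $-2(\dx-\vr)(Qz^0) \in L^2H^{-1}$.
Thus \eqref{semigroup} and Young's inequality finish the proof.
\end{proof}

\section{Energy estimates} \label{S:energy}

We begin with an inequality for functions of one variable.

\begin{lem} \label{lem:key}
For $K \ge 0$ and $v \in H^2(\R)$,
\[
\int v (v')^2 dx \le \frac54 \int (v''+Kv+v^2)^2 dx.
\]
\end{lem}

\begin{proof}
We may take $v \in C_0^\infty$.
It suffices to prove the inequality on each component of $\{ v' \neq 0 \}$.
By reflection, we assume $p:=v'>0$ there.
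Set $h = v+\frac43K$ and
\[
\Phi(v,p) := \min_{\delta>h_-} \Big( \frac{4p^3}{9(h+\delta)} + \frac{24}{7} \delta^{7/2} \Big) - \frac{24}{7} h_-^{7/2}.
\]
This function is $C^1$ for $p>0$.
It tends to zero with $p$, locally uniformly in $v$, as the choice $\delta=h_-+p$ shows.
At the minimizer, with $\ell=h+\delta$, we have
\[
p^3 = 27\ell^2\delta^{5/2}, \quad \Phi_p = \frac{4p^2}{3\ell}, \quad \Phi_v = -\frac{4p^3}{9\ell^2} + 12h_-^{5/2}.
\]
With $\sigma=v''+Kv+v^2$, the inequality $\frac54\sigma^2 \ge \Phi_p\sigma-\frac15\Phi_p^2$ gives
\[
\frac54\sigma^2 - vp^2 \ge \frac{d}{dx}\Phi(v,v') + S, \quad
S := -p\Phi_v - \frac15\Phi_p^2 + (Kv+v^2)\Phi_p - vp^2.
\]
Since $\Phi$ vanishes at both ends of the component, it remains to show that $S \ge 0$.
Substitution yields
\[
\frac{\ell S}{p^2} = \ell^{1/3}\delta^{5/3} \Big( \frac45 - 4y^{5/2} \Big) + v \Big( \frac v3-\delta \Big), \quad y := \frac{h_-}{\delta} \in [0,1).
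\]
If $h \ge 0$, then $y=0$ and $\ell \ge \delta$, so the right side is at least $(\frac45-\frac34)\delta^2$.
If $h<0$, then $\ell=(1-y)\delta$ and $v \le -y\delta$.
We use $2y^{5/2} \le y^2+y^3$ and the tangent line bound $(1-y)^{-1/3} \ge \frac13(16y-8)$ to get
\begin{align*}
\frac{\ell^{2/3}S}{p^2\delta^{5/3}}
& \ge \frac45 - 4y^{5/2} + y \Big( 1+\frac y3 \Big) (1-y)^{-1/3} \\
& \ge \frac45 + \frac{-24y+22y^2-2y^3}{9}
\ge \frac{20}{9} \Big( y-\frac35 \Big)^2 \ge 0. \qedhere
\end{align*}
\end{proof}

For $K \ge 0$, we define
\begin{gather*}
\lambda := K+\eps^2K^2, \quad \lambda' := 2K+4\eps^2K^2, \quad s := -\lambda-\lambda', \\
A := L_\eps-\lambda, \quad B := -2\dx^2+4\eps^2\dx^4-\lambda', \quad r := -u_{xx}-Ku.
\end{gather*}
Here $s$ is the group velocity at frequency $\sqrt K$, and it ranges over $(-\infty,0]$.
We shall see that the flux of the conserved density $h := \frac12 uAu-\frac13u^3$ across a line of speed $s$ is $-\frac12(f_2+f_3+f_4)$, up to a total derivative, where
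\[
f_2 := Au \cdot (A+B)u, \quad f_3 := -u^2(2A+B)u-\frac{\lambda'}3u^3, \quad f_4 := u^4.
\]
We write $\Fc_j = \Fc_j[u] := \int f_j dx$.

\begin{lem} \label{lem:coer}
There exist $m_1>0$ and $\theta<1$ such that
\[
|\Fc_3| \le \theta (\Fc_2+\Fc_4)
\]
for all $K \ge 0$, $0<\eps \le 1$, and $u \in H^4(\R)$ with $\eps^{3/2}\| u \| \le m_1$.
\end{lem}

\begin{proof}
By scaling, we take $\eps=1$.

First, we treat small $K$.
With $D=K-\dx^2$, we have $Au=(1+D)r$ and $Bu=(2+4D)r$.
Hence
\[
\Fc_2 = 3\| r \|^2+8\lr{r,Dr}+5\| Dr \|^2, \quad
\Fc_3 = \Fc_3^0 - 6\lr{u^2,Dr} - \frac43K^2 \int u^3,
\]
where $\Fc_3^0 := -\int (4u^2r+\frac23Ku^3)$.
Integration by parts gives
\[
3\| r \|^2+\Fc_3^0+\frac{25}{27}\Fc_4 = 3 \Big\| r-\frac59u^2 \Big\|^2 - \frac43 \int uu_x^2.
\]
This is nonnegative by Lemma \ref{lem:key} with $v=\frac59u$.
Applying this to all real multiples of $u$, we obtain
\[
|\Fc_3^0| \le \frac{10}{3} \| r \| \Fc_4^{1/2} \le \frac{5}{\sqrt{27}} (\Fc_2+\Fc_4).
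\]
In particular, $K|\int u^3| \lesssim \Fc_2+\Fc_4$.
Moreover,
\begin{gather*}
\lr{u^2,Dr}^2 \le \lr{r,Dr} (K\Fc_4+4\| uu_x \|^2), \\
3\| uu_x \|^2 = \int u^3r+K\Fc_4 \le \| u \| \Fc_4^{1/2} \| r \|_{L^\infty}+K\Fc_4.
\end{gather*}
Since $\| r \|_{L^\infty}^2 \lesssim \Fc_2$, we get $|\Fc_3-\Fc_3^0| \lesssim (K+\| u \|)^{1/2}(\Fc_2+\Fc_4)$ for $K \le 1$.
This proves the lemma for $K \le K_0$, with a small absolute constant $K_0$.

Second, let $K \ge K_0$.
We replace $u$ by $\lambda^{-1}u(x/\sqrt K)$, whose norm is $O(m_1)$.
With $\vartheta = \frac{K}{1+K} \gtrsim 1$, this reduces us to $\lambda'=2+2\vartheta$ and the symbols
\begin{align*}
q(\xi) &:= A(A+B) = (\xi^2-1)^2(1+\vartheta\xi^2)(3+2\vartheta+5\vartheta\xi^2), \\
T(\xi) &:= 2A+B = (\xi^2-1)(4+2\vartheta+6\vartheta\xi^2).
\end{align*}
Let $\eta>0$ be small.
Write $u=u_1+u_2$, where $u_1 = \Re(\alpha(x)e^{ix})$ is the part of $u$ with $||\xi|-1| \le \eta$.
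Then
\[
\| u_2 \|_{H^4}^2 \lesssim \eta^{-2}\Fc_2, \quad \| u^2-u_1^2 \| \lesssim \eta^{-1}m_1\Fc_2^{1/2}.
\]
The terms of $\Fc_3$ without $u_2$ vanish.
Those with at least two factors $u_2$ are $O(\eta^{-2}m_1\Fc_2)$.
The remaining ones are
\[
-\lr{u_1^2,(T+\lambda')u_2} - 2\lr{u_1Tu_1,u_2}.
\]
They involve only frequencies of $u_2$ within $2\eta$ of $0$ or $\pm2$, where $q \sim 1$.
Bernstein's inequality gives $\| Tu_1 \|_{L^4} \lesssim \eta\| u_1 \|_{L^4}$.
In $u_1^2 = \frac12|\alpha|^2+\frac12\Re(\alpha^2e^{2ix})$, the two summands carry $\frac23$ and $\frac13$ of $\| u_1^2 \|^2$.
With $m=(T+\lambda')^2/q$, the Cauchy-Schwarz inequality therefore gives
\[
|\Fc_3| \le \Big( \frac23m(0)+\frac13m(2)+C\eta \Big)^{1/2} \Fc_2^{1/2} \| u_1^2 \| + C\eta^{-2}m_1\Fc_2.
\]
For $0 \le \vartheta \le 1$,
\[
m(0) = \frac{4}{3+2\vartheta} \le \frac43, \quad m(2) = \frac{(14+80\vartheta)^2}{27+306\vartheta+792\vartheta^2} \le 8.
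\]
Thus $\frac23m(0)+\frac13m(2) \le \frac{32}9<4$.
We conclude by choosing $\eta$, and then $m_1$, small.
\end{proof}

Next, we localize this estimate.

\begin{prop} \label{prop:energy}
There exist $Z>0$ and a function $\Psi$ with $\Psi(-\infty)=0$, $\Psi' \sim e^{-|x|/Z}$, and $|\Psi^{(j)}| \lesssim_j \Psi'$ for $j \ge 1$, such that the following holds.
Let $u$ be an $H^2$ solution to \eqref{Keps} with $F=0$, $\eps>0$, and $\eps^{3/2}\| u \| \le m_1$.
Let $X(t)$ and $R(t) \ge 1$ be locally Lipschitz, with
\[
|\dot X-s|+|\dot R|+R^{-1} \le \Lambda_1(t)+\Lambda_2(t), \quad \Lambda_1,\Lambda_2 \ge 0.
\]
Then, for $\varphi=\Psi((x-X)/R)$, we have in the sense of distributions
\begin{equation} \label{energy}
\frac{d}{dt} \int \varphi h + \frac1C \int \varphi_x (r^2+u^4) \le C \Big( \Lambda_1^4+\frac{\Lambda_2^2}{R} \| u \|^2 \Big),
\end{equation}
where $C$ depends only on $K$.
\end{prop}

\begin{proof}
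By continuous dependence in $H^2$, we may assume that $u$ is smooth.
Take $\chi \in C_0^\infty$ with $0 \le \chi \le 1$ and $\int\chi^4/\int\chi^2$ close to $1$.
Put $\chi_j=\chi^j/\int\chi^j$ and
\[
\Psi' := \sech(\cdot/Z)*\chi_2*\chi_3*\chi_4.
\]
Then $\Psi'=\omega_j*\chi^j$ for $j=2,3,4$, with $\omega_j \sim \Psi'$.
For large $Z$, the ratios $\omega_j/\omega_2$ are uniformly close to $1$.
We also set
\[
n_0 := |u|+|u_x|+\eps^2(|u_{xx}|+|u_{xxx}|), \quad n_1 := |r|+\eps^2|r_{xx}|+u^2,
\]
so that $|Au|+|Bu| \lesssim n_1$ and $|h| \lesssim |u|n_1$.

With $z=Au-u^2$, the equation reads $u_t=z_x+\lambda u_x$.
Hence
\[
\frac{d}{dt} \int \varphi h = \int (\varphi_t-\lambda\varphi_x)h - \frac12 \int \varphi_xz^2 - \frac12 \lr{\dx[L_\eps,\varphi]u,z}.
\]
Here $\dx[L_\eps,\varphi]u = \varphi_x(B+\lambda')u+O(R^{-1}\varphi_xn_0)$ and $h=\frac12uz+\frac16u^3$.
It follows that
\begin{equation} \label{flux}
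\frac{d}{dt} \int \varphi h = \int (\varphi_t+s\varphi_x)h - \frac12 \sum_{j=2}^4 \int \varphi_xf_j + O \Big( \frac1R \int \varphi_xn_0n_1 \Big).
\end{equation}

Let $u_\zeta = \chi((x-X)/R-\zeta)u$.
The commutators of $A$ and $B$ with this cutoff are $O(R^{-1}n_0)$ on its support.
Thus $\Psi'=\omega_j*\chi^j$ gives
\[
\sum_j \int \varphi_xf_j = \frac1R \int \sum_j \omega_j(\zeta) \Fc_j[u_\zeta] d\zeta + O \Big( \int \varphi_x \Big( \frac{n_0n_1}{R}+\frac{n_0^2}{R^2} \Big) \Big).
\]
By Lemma \ref{lem:coer}, the integrand in $\zeta$ is $\gtrsim \omega_2(\Fc_2+\Fc_4)[u_\zeta]$.
We use $\Fc_2 \ge 3\| r \|^2+5\eps^4\| r_{xx} \|^2$ for $u_\zeta$ and commute the cutoff back.
This gives
\[
\sum_j \int \varphi_xf_j \ge \frac1C \int \varphi_xn_1^2 - \frac{C}{R^2} \int \varphi_xn_0^2.
\]
Interpolation on unit intervals yields $\int\varphi_xn_0^2 \le \eta\int\varphi_xn_1^2+C_\eta\int\varphi_xu^2$ for any $\eta>0$, uniformly in $\eps$.
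Finally, $|\varphi_t+s\varphi_x| \le (\Lambda_1+\Lambda_2)\lr{(x-X)/R}\varphi_x$.
So \eqref{flux} implies
\[
\frac{d}{dt} \int \varphi h + \frac1C \int \varphi_xn_1^2 \lesssim (\Lambda_1^2+\Lambda_2^2) \int \Big\langle \frac{x-X}{R} \Big\rangle^2 \varphi_xu^2.
\]
The last integral is $O((\int\varphi_xu^4)^{1/2})$, and also $O(R^{-1}\| u \|^2)$.
Using the first bound with $\Lambda_1$ and the second with $\Lambda_2$, we obtain \eqref{energy}.
\end{proof}

\section{Decay estimates} \label{S:decay}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\| u_0 \| \le m_1$.
If the assertion fails, there are $\delta>0$, $t_n \to \infty$, and $x_n$ with $\limsup x_n/t_n \le 0$ and $|u(t_n,x_n)| \ge \delta$.
Applying \eqref{mass} with a cutoff at scale $Mt_n$, we see that the mass of $u(t_n)$ in $x<-Mt_n$ is $O(M^{-1})+o(1)$.
Since $u$ is uniformly continuous, $x_n/t_n$ is bounded.
We may thus assume $x_n=st_n+d_n$ with $s \le 0$ and $d_n=o(t_n)$.
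Fix the $K$ corresponding to $s$.

The function $I(t) = \int \Psi((x-st)/\sqrt t)h \, dx$ is bounded, and $\dot I \le Ct^{-2}$ by \eqref{energy}.
Hence $I(t)$ converges as $t \to \infty$.

We now deform the weight on $[t_n/2,2t_n]$ so that it concentrates at $(t_n,x_n)$.
Take $\zeta_1,\zeta_2 \in C_0^\infty((\frac12,2))$ with $\zeta_1=1$ and $\zeta_2=0$ near $1$, and with $\zeta_2=1$ on $\supp\zeta_1'$.
For $R_0 \ge 1$, set
\begin{gather*}
R_1(t) = \min(t,R_0^2+4|t-t_n|)^{1/2}, \\
X(t) = st+d_n\zeta_1(t/t_n), \quad R(t) = R_1(t)+|d_n|\zeta_2(t/t_n)^2.
\end{gather*}
At both endpoints this is the weight defining $I$.
We can take $\Lambda_1=3/R_1$ and $\Lambda_2=C|d_n\zeta_2(t/t_n)|/t_n$, so that $\Lambda_2^2/R \lesssim |d_n|t_n^{-2}$.
Then \eqref{energy} gives
\[
\int_{t_n/2}^{2t_n} \int \varphi_xu^4 \, dxdt \lesssim |I(t_n/2)-I(2t_n)| + \frac1{R_0^2} + \frac{1+|d_n|}{t_n}.
\]
A fixed neighborhood of $(t_n,x_n)$ contributes at least $\delta'/R_0$ to the left side, where $\delta'>0$ is independent of $R_0$ and of large $n$.
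Letting $n \to \infty$ and then $R_0 \to \infty$, we reach a contradiction.
\end{proof}

We turn to decay on the right.
For $0<\sigma \le 1$, we put
\[
\gamma = \sqrt{\sigma/8}, \quad \phi(x) = (1+e^{-\gamma x})^{-1}.
\]
Then $|\phi'''| \le \gamma^2\phi'$ and $|\phi^{(5)}| \le \gamma^4\phi'$.
To measure the forcing, we write
\[
[F,u] := \sup \{ |\lr{F,\psi u}| \colon \| \psi \|_{W^{1,\infty}} \le 1 \}.
\]
The next lemma is a version of the monotonicity in \cite{MM01}.

\begin{lem} \label{lem:mono}
There exists $\delta_\sigma>0$ such that the following holds.
Let $u \in C([t_0,t_1];H^2)$ solve \eqref{Keps}.
Suppose that, for $t_0 \le t \le t_1$ and $j \in \N$,
\[
y(t_1)-y(t) \ge 2\sigma(t_1-t), \quad \mu_u(t,y(t)) \le \delta_\sigma^2, \quad \int_{y(t)-j}^{y(t)-j+1} u^2 \le Me^{\gamma j/2}.
\]
Then, for $x \ge 0$,
\begin{align*}
\mu_u(t_1,y(t_1)+x) \le {} & 2 \int \phi \big( \xi-y(t_1)-x+\sigma(t_1-t_0) \big) u(t_0,\xi)^2 d\xi \\
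& + C_{\sigma,M}e^{-\gamma x} + C \int_{t_0}^{t_1} [F,u] dt.
\end{align*}
\end{lem}

\begin{proof}
We use \eqref{mass} with $\varphi=\phi(\cdot-y(t_1)-x+\sigma(t_1-t))$.
The quadratic terms are at most $-\int\varphi_x(2u_x^2+\frac34\sigma u^2)$.
On a unit interval where $u$ has $L^2$ norm $m$, we have
\[
\int |u|^3 \le \eta \int u_x^2+C_\eta(m^3+m^{10/3}).
\]
Thus the cubic term is absorbed to the right of $y(t)$.
On the left, it leaves an error
\[
C_M \sum_j e^{-\gamma(x+\sigma(t_1-t)+j)} e^{5\gamma j/6},
\]
whose time integral is $O(e^{-\gamma x})$.
\end{proof}

Let $\Theta=0$ on $(-\infty,1]$ and $\Theta=1$ on $[2,\infty)$, with $\Theta'$ a positive multiple of $\exp(-\frac1{(x-1)(2-x)})$ in between.
Then $|\Theta'''| \lesssim (\Theta')^{1/2}$ and $-\Theta''' \le C\Theta$.
For $u(t) \neq 0$, we define the front by
\begin{align*}
a_u(t) &:= \inf \Big\{ a \colon \int \Theta \Big( \frac{x-a}{y} \Big) u(t,x)^2 dx \le y^{-3} \text{ for all } y>0 \Big\} \in (-\infty,\infty], \\
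\ab_u(t) &:= \sup_{t' \le t} a_u(t').
\end{align*}
This definition commutes with translations and dilations.
We have
\begin{equation} \label{tail}
\mu_u(t,a_u(t)+y) \le 8y^{-3} \quad (y>0).
\end{equation}
Conversely, a bound $\mu_u(t,x_0+x) \le Me^{-\gamma x}$ for $x \ge 0$ implies $a_u(t) \le x_0+C_{M,\gamma}$.

In the rest of this section $F=0$.
Set $I_y(t) := \int\Theta(x/y)u^2dx$.
If $y \ge 1$ and $\delta := \| u(t) \|_{H^{-1}(y,2y)}$ is small, then
\begin{equation} \label{dyadic}
\dot I_y + \frac1y \int \Theta' \Big( \frac xy \Big) (u_x^2+\eps^2u_{xx}^2) \lesssim \frac{y^{-2}+\delta}{y} \int_y^{2y} u^2.
\end{equation}
Indeed, with $\chi^2=\Theta'(x/y)$, this follows from \eqref{mass} and the bounds
\[
\Big| \int \chi^2u^3 \Big| \lesssim \delta\| \chi u \|_{H^1}^2, \quad
\Big| \int \Theta''' \Big( \frac xy \Big) u_x^2 \Big| \lesssim \| \chi u_{xx} \| \| u \|_{L^2(y,2y)}+\| u \|_{L^2(y,2y)}^2.
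\]
We say that $y$ is \emph{$M$-good} on $[0,T]$ if
\[
\sup_{0 \le t \le T} \| u(t) \|_{H^{-1}(y,2y)} \le My^{-3/2}, \quad \int_0^T \int_y^{2y} u^2 \le My^{-2}.
\]
For such $y \ge y_0(M)$, \eqref{dyadic} gives
\begin{equation} \label{good}
I_y(t) \le I_y(0)+C_My^{-9/2} \quad (0 \le t \le T).
\end{equation}
For $X,y>0$, we have $\Theta(\frac{x-2X}{y}) \le \Theta(\frac{x}{y+X})$ and $y^{-3}-(y+X)^{-3} \ge 3X(y+X)^{-4}$.
Hence, if $a_u(0) \le 0$ and \eqref{good} holds at the scale $y+X$, then
\begin{equation} \label{shift}
\int \Theta \Big( \frac{x-2X}{y} \Big) u(t)^2 \le y^{-3} \quad \text{provided that } 3X(y+X)^{1/2} \ge C_M.
\end{equation}

\begin{lem} \label{lem:front}
Let $T,\eta,M,y_1>0$.
There exists $\delta>0$, independent of $\eps$, such that $a_u(0) \le 0$ implies $a_u \le \eta$ on $[0,T]$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\mu_u(t,0) \le \delta$ and $\mu_u(t,y) \le My^{-3}$ for $0 \le t \le T$ and $y \ge y_1$;
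\item[(ii)] $\| u \|^2 \le \delta$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i), all large scales are good.
So \eqref{shift} applies with $X=\eta/2$ for $y \ge y_2(T,\eta,M,y_1)$.
For $y \le y_2$, it suffices to take $\delta=y_2^{-3}$.
In case (ii), we apply Lemma \ref{lem:mono} with $\sigma=1$ and send the curve to $-\infty$.
Together with \eqref{tail}, this gives $\mu_u(t,y) \le 2\int\phi(\xi-y+t)u(0,\xi)^2d\xi \lesssim y^{-3}$ for $y \ge 4T$.
Thus (i) applies.
\end{proof}

\section{The KdV limit} \label{S:KdV}

This section is devoted to the following proposition.

\begin{prop} \label{prop:limit}
For $n \in \N$, let $\Omega_n$ be a set of nonzero global $H^2$ solutions $U$ to \eqref{Kaw} with $\ab_U$ finite, invariant under translations in $t$ and $x$.
Assume that $\sup_{U \in \Omega_n} \| U \| \to 0$.
Assume also that some $U \in \Omega_n$ satisfies $\ab_U(t) \le \beta_nt+C_n$ for $t \le 0$, where $\beta_n>0$.
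Then, along a subsequence, there exist $\eps_n \to 0$ such that the sets $\Omega_n$, dilated by $\eps_n$, have the following properties.
\begin{enumerate}
\item[(i)] $\ab_U(t+1)-\ab_U(t)$ is bounded uniformly in $n$, $U \in \Omega_n$, and $t$.
\item[(ii)] If $U_n \in \Omega_n$ and $\sup_n \ab_{U_n}(0)<\infty$, then a subsequence of $U_n(0)$ converges in $Y$ to a function $U_\infty$ with $-\dx^2-\frac13U_\infty \ge -\frac14$.
\item[(iii)] There is a sequence as in \textup{(ii)} with $U_n(0) \to Q_{0,1}$ in $Y$.
\end{enumerate}
\end{prop}

We first choose the scale.
Let $\Gamma \ge 3$ be an absolute constant, to be fixed after Lemma \ref{lem:slow}.
The function
\[
\omega_n(\tau) := \sup_{U \in \Omega_n} \big( \ab_U(\tau)-\ab_U(0) \big)
\]
is subadditive and grows at least linearly.
For fixed $\tau$, it tends to zero as $n \to \infty$, by Lemma \ref{lem:front} (ii).
Let $\tau_n$ be the least $\tau \in 2^{\N_0}$ with $\omega_n(\tau)>\Gamma\tau^{1/3}$.
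Then $\tau_n \to \infty$.
After dilation by $\eps_n=\tau_n^{-1/3}$, we have, for large $n$,
\begin{equation} \label{scale}
\Gamma<\omega_n(1) \le 2\Gamma.
\end{equation}
For $U \in \Omega_n$, we set
\[
b(t) = b_U(t) := \int_t^{t+1} \ab_U(t')dt', \quad D(t,x) := 1+(b(t)-x)_+.
\]
Thus $\ab_U(t) \le b(t) \le \ab_U(t+1)$ and $0 \le \dot b \le 2\Gamma$.
The dilated masses need not be bounded, but we have the following local bound.

\begin{lem} \label{lem:apriori}
For large $n$, $U \in \Omega_n$, and $(t_0,x_0) \in \R^2$,
\[
\int_{x_0}^{x_0+1} U(t_0)^2 + \int_{t_0}^{t_0+1} \int_{x_0}^{x_0+1} (U_{xx}^2+U^4) \lesssim \Gamma^4D(t_0,x_0),
\]
with an absolute implicit constant.
\end{lem}

\begin{proof}
Let $S$ be the supremum over $(t_0,x_0)$ of the double integral divided by $D(t_0,x_0)$.
It is finite because $U \in L^\infty H^2$.
We use Proposition \ref{prop:energy} with $K=0$ and $R=1$.

Consider an interval $[t_1,t_1+1]$ on which $X(t) \ge b_1+X_0$, where $b_1=b(t_1+1)$ and $X_0$ is large.
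We claim that
\begin{equation} \label{endpoints}
\int_{t_1}^{t_1+1} \Big| \int \varphi h \Big| dt \lesssim 1+e^{-X_0/Z}S.
\end{equation}
We have $|\int\varphi h| \lesssim \int\varphi(U^2+U_x^2+\eps_n^2U_{xx}^2+|U|^3)$.
By \eqref{tail} and \eqref{dyadic},
\[
\int_{t_1}^{t_1+1} \int \Theta' \Big( \frac{x-b_1}{y} \Big) (U_x^2+\eps_n^2U_{xx}^2) \lesssim y^{-2}
\]
for $y$ above an absolute constant $y_0$.
Integrating against $dy/y$, we find that the region $x>b_1+2y_0$ contributes $O(1)$.
A unit interval at distance $j$ to the left of this region contributes $O(e^{-(X_0+j)/Z}(1+S)(1+j))$.
This proves \eqref{endpoints}.

Now take $X(t)=x_0+(t_0-t)_++4\Gamma(t-t_0-1)_+$ and $\ell=D(t_0,x_0)+X_0+2$.
Then \eqref{endpoints} applies with $t_1=t_0-\ell-1$ and with $t_1=t_0+\ell+1$.
We integrate \eqref{energy}, with $\Lambda_1=5\Gamma$ and $\Lambda_2=0$, and average the endpoints over these two intervals.
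This yields $S \lesssim \Gamma^4X_0+e^{-X_0/Z}S$.
A large absolute $X_0$ gives $S \lesssim \Gamma^4$.
The bound at time $t_0$ follows from \eqref{mass} with a compactly supported weight.
\end{proof}

Consider a sequence $U_n \in \Omega_n$ with $b_{U_n}(0)=0$.
By Lemma \ref{lem:apriori} and the Aubin-Lions lemma, a subsequence converges locally in $C_tH^{-1}_x \cap L^2_tH^1_x$.
For compactly supported weights, the right side of \eqref{mass} then converges in $L^1_{\rm loc}(dt)$.
So the convergence also holds locally in $C_tL^2_x$.
By \eqref{tail} and Lemma \ref{lem:apriori}, it holds in $Y$, locally uniformly in $t$.
We write the limit as $-3V$, and we may assume that $b_{U_n} \to b$ locally uniformly.
Then
\begin{equation} \label{KdV}
V_t+V_{xxx}-6VV_x=0, \quad V \in C(\R;L^2_{\rm loc}) \cap L^2_{\rm loc}(\R;H^2_{\rm loc}).
\end{equation}
Let $\Kc$ be the set of all subsequential limits $(V,b)$.
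By a diagonal argument it is compact.
It is invariant under the shifts
\[
(V,b) \mapsto \big( V(\cdot+\tau,\cdot+b(\tau)),\ b(\cdot+\tau)-b(\tau) \big).
\]

We call a pair $(V,b)$ \emph{admissible} if \eqref{KdV} holds, $b$ is nondecreasing and Lipschitz, $b(0)=0$, and
\begin{gather*}
\mu_V(t,b(t)+y) \lesssim y^{-3} \ (y \ge 1), \quad \| V(t) \|_{L^2(x,x+1)} \lesssim D(t,x), \\
\| \lr{x}^{-1}V(t) \|_{L^\infty} \in L^1_{\rm loc}(dt).
\end{gather*}
Elements of $\Kc$ are admissible.
For the last condition, note that $\| V \|_{L^\infty}^3 \lesssim 1+\int(V_{xx}^2+V^4)$ on each interval $(j,j+1)$.
We multiply by $\lr{j}^{-3}$, sum, and use Lemma \ref{lem:apriori}.

\begin{lem} \label{lem:Lax}
Let $(V,b)$ be admissible.
Then $H(t)=-\dx^2+V(t)$ is in the limit point case at $\pm\infty$.
For $z \in \mathbb{C}$, the Lax system
\begin{equation} \label{Lax}
H(t)\psi=z\psi, \quad \psi_t=(2V+4z)\psi_x-V_x\psi
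\end{equation}
has a unique solution with prescribed $(\psi,\psi_x)$ at one point.
It is entire in $z$, and Wronskians are constant.
If $\psi(t)$ is square integrable near $+\infty$, or near $-\infty$, for one $t$, then it is so for all $t$.
\end{lem}

\begin{proof}
If $H\psi=z\psi$ and $\psi$ is in $L^2$ near one end, local elliptic estimates give $\lr{x}^{-2/3}\psi_x \in L^2$ there.
The Wronskian of two independent such solutions would make $\lr{x}^{-2/3}$ integrable.
So we are in the limit point case.

The compatibility condition of \eqref{Lax} is \eqref{KdV}.
To justify this at the present regularity, mollify $V$; this produces an error in \eqref{KdV} tending to zero in $L^1_{\rm loc}$.
Solve for $(\psi,\psi_x)$ first in $t$, along a line $x=x_0$ on which $V,V_x,V_{xx},V^2$ converge in $L^1_{\rm loc}(dt)$.
Then solve in $x$ and pass to the limit.
Both systems are traceless, so Wronskians are constant.

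The density $\rho=|\psi|^2$ satisfies
\[
\rho_t=\dx \big( 2\rho_{xx}+(12\Re z-6V)\rho \big).
\]
We test this with $\Theta(x-\xi(t))(1-\Theta(x))$, where $\dot\xi=C_z(1+\| \lr{x}^{-1}V \|_{L^\infty})\lr{\xi}$ and $\xi$ is very negative.
For large $C_z$, the terms with $\Theta'(x-\xi)$ are nonpositive.
Since $-\Theta''' \le C\Theta$, Gronwall's inequality applies uniformly in $\xi$.
Letting the initial value of $\xi$ tend to $-\infty$, we see that square integrability near $-\infty$ propagates forward in time.
By symmetry, square integrability near $+\infty$ propagates backward.
If a nonzero square integrable solution exists at every time, the opposite directions follow, since that solution is unique up to a factor.
This is the case at both ends for $z \notin \R$, and at $+\infty$ for $z<0$.
The last assertion of the lemma is meant, and will be used, only in these cases.
\end{proof}

For $k>0$, let $f_k$ be a nonzero real solution to \eqref{Lax} with $z=-k^2$ which is in $L^2$ near $+\infty$.
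Where $f_k \neq 0$, the function $w=k+\dx f_k/f_k$ satisfies
\begin{equation} \label{Miura}
V=w_x-2kw+w^2, \quad w_t+w_{xxx}=6(w^2-2kw)w_x.
\end{equation}
If $\| V(t) \|_{L^2(x,\infty)}$ is small, we can solve the first equation from $+\infty$ by contraction.
Then $f_k$ has no zero in $[x,\infty)$, and
\begin{equation} \label{wright}
\| w(t) \|_{H^1(x,\infty)} \lesssim_k \| V(t) \|_{L^2(x,\infty)},
\end{equation}
locally uniformly in $k$.
If $f_k$ has no zero at all, we also have
\begin{equation} \label{wleft}
|w(t,x)| \lesssim_k 1+\| V(t) \|_{L^1(x-1,x+1)}.
\end{equation}
Otherwise, comparison in the Riccati equation for $w-\int_x V$ would give blow-up within distance one of $x$.

Suppose that $H(t) \ge 0$ for all $t$, so that no $f_k$ has a zero.
Given $0<\sigma \le 1$, take $k^2=\sigma/32$ and $\varphi=\phi(x-x_0-\sigma t)$.
From \eqref{Miura} and $8k|w|^3 \le 2w^4+8k^2w^2$, we get
\begin{equation} \label{Gardner}
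\frac{d}{dt} \int \varphi w^2 = \int (\varphi_t+\varphi_{xxx})w^2 - \int \varphi_x(3w_x^2+3w^4-8kw^3) \le -\frac1{C_\sigma} \int \varphi_xV^2.
\end{equation}
Spatial cutoffs can be removed here thanks to \eqref{wright} and \eqref{wleft}.

The next two lemmas relate the speed of the front to the negative spectrum.

\begin{lem} \label{lem:fast}
Let $(V,b)$ be admissible.
The negative spectrum of $H(t)$ is independent of $t$.
If it contains $-k_0^2$, then
\[
b(t) \ge 4k_0^2t-o(|t|) \quad \text{as } t \to \pm\infty.
\]
\end{lem}

\begin{proof}
Let $I$ be an open interval with compact closure in $(-\infty,0)$, and let $X$ be large.
For complex $z$ near $I$, let $f$ be the solution to \eqref{Lax} which is in $L^2$ near $+\infty$ and has $f(0,X)=1$.
Let $\theta$ be the solution with $(\theta,\theta_x)(0,X)=(0,1)$.
Both are analytic in $z$ and real on $I$.
By Lemma \ref{lem:Lax}, for nonreal $z$ the solution in $L^2$ near $-\infty$ is $\theta+m(z)f$, with $m$ independent of $t$.
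Thus the diagonal Green function of $H(t)$ is $f\theta+mf^2$.

Let $\nu_{t,x}$ be the diagonal at $x$ of the spectral resolution of $H(t)$.
Stieltjes inversion gives
\[
d\nu_{t,x}(z)=f(t,x;z)^2 \, d\nu_{0,X}(z) \quad \text{on } I.
\]
Hence $I$ meets the spectrum of $H(t)$ exactly when $\nu_{0,X}(I)>0$.
This proves the first assertion.

The number $\nu_{t,x}(I)$ is the squared norm of evaluation at $x$ on the spectral subspace of $I$.
By local elliptic regularity, it is bounded uniformly in $t$ at $x=b(t)+X$.
On the other hand, take $z=-k^2$ and $\chi \in C_0^\infty((0,1))$ with $\int\chi=1$.
By \eqref{Lax} and \eqref{wright},
\begin{align*}
\frac{d}{dt} \int \chi(x-b-X) \log|f| \, dx
&= \int \chi(x-b-X) \big\{ (\dot b+2V-4k^2)(w-k)-V_x \big\} dx \\
&= k(4k^2-\dot b)+O(X^{-3/2}).
\end{align*}
Therefore
\[
\log|f(t,b(t)+X;-k^2)| = k(4k^2t-b(t))+O(1+X^{-3/2}|t|).
\]
If $-k_0^2 \in I$, then $\nu_{0,X}(I)>0$, so the infimum of the left side over $I$ is bounded above uniformly in $t$.
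We conclude by taking $X$ large and $I$ short.
\end{proof}

\begin{lem} \label{lem:slow}
Let $(V,b) \in \Kc$ be the limit of $U_n$, and suppose $H(0) \ge 0$.
Then, for $0<\sigma \le 1$ and $T \ge 1$,
\[
\limsup_{n \to \infty} \big( \ab_{U_n}(T)-\ab_{U_n}(0) \big) \le 4\sigma T+C_\sigma\log\Gamma,
\]
where $C_\sigma$ depends only on $\sigma$.
\end{lem}

\begin{proof}
After translating by at most $2\Gamma$ and passing to a subsequence, we have $\ab_{U_n}(0)=0$.
By \eqref{tail}, \eqref{wright}, \eqref{wleft}, and Lemma \ref{lem:apriori},
\[
\int \phi(x-x_0)w(0)^2 \lesssim_\sigma x_0^{-3}+\Gamma^5e^{-\gamma x_0/2} \lesssim_\sigma x_0^{-3} \quad \text{for } x_0 \ge C_\sigma'\log\Gamma.
\]
Put $X=2\sigma T+2C_\sigma'\log\Gamma$ and let $y \ge X$.
We use \eqref{Gardner}, which applies by Lemma \ref{lem:fast}.
With $x_0=y/2$, it gives $\| w(t) \|_{L^2(y,\infty)} \lesssim_\sigma y^{-3/2}$ on $[0,T]$.
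By \eqref{Miura}, the same bound holds for $\| V(t) \|_{H^{-1}(y,2y)}$.
Integrating \eqref{Gardner} over $x_0 \in [y/2,2y]$ gives $\int_0^T\int_y^{2y}V^2 \lesssim_\sigma y^{-2}$.
Thus every $y \ge X$ is good for $-3V$, with a constant depending only on $\sigma$.

It follows that \eqref{good} holds for $-3V$ and $y \ge X$.
For large $n$, it then holds for $U_n$ and $X \le y \le 8\Gamma T$, with twice the constant.
Scales $y \ge 8\Gamma T$ are good for $U_n$ with an absolute constant, by \eqref{tail} and \eqref{scale}.
If $C_\sigma'$ is large enough, \eqref{shift} now shows that $a_{U_n} \le 2X$ on $[0,T]$.
\end{proof}

We fix $\Gamma$ so that $4+C_1\log\Gamma<\Gamma$.

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Let $c_*$ be the supremum of $4k^2$ over all negative spectral points $-k^2$ of all elements of $\Kc$.
By \eqref{scale} and Lemma \ref{lem:slow} with $\sigma=T=1$, such points exist.
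By Lemma \ref{lem:fast}, $0<c_* \le 2\Gamma$.

For $c<c_*$, Lemma \ref{lem:fast} provides an element with $b(t)-ct \to \infty$ as $t \to \infty$.
We shift it to times $t_j \to \infty$ at which $b(t)-ct$ attains its maximum over $[0,t_j]$.
Letting $j \to \infty$ and then $c \to c_*$, we obtain $(V,b) \in \Kc$ with
\begin{equation} \label{extremal}
b(t) \le c_*t \quad (t \le 0).
\end{equation}
Lemma \ref{lem:slow}, applied on long intervals $[-T,1]$ with $4\sigma<c_*$, shows that $H(t)$ is not nonnegative.
By Lemma \ref{lem:fast} as $t \to -\infty$, each negative spectral point $-k^2$ has $4k^2 \ge c_*$.
Hence the negative spectrum is the single eigenvalue $-k_*^2$, where $4k_*^2=c_*$.

We remove this eigenvalue by commutation (see \cite{Dei78}).
The ground state $f=f_{k_*}$ has no zeros.
Put $p=f_x/f$ and
\[
\wt V := -p_x+p^2-k_*^2 = -V+2(p^2-k_*^2).
\]
By \eqref{Miura}, $p_t+p_{xxx}=6(p^2-k_*^2)p_x$.
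This equation is invariant under $p \mapsto -p$, so $\wt V$ solves \eqref{KdV}.
The pair $(\wt V,b)$ is admissible by \eqref{wright} and \eqref{wleft}, since Lemma \ref{lem:apriori} gives $p^2 \lesssim D$.
If $\mathcal{D}$ denotes the closure of $\dx-p$, then
\[
\mathcal{D}^*\mathcal{D}=H+k_*^2, \quad \mathcal{D}\mathcal{D}^*=-\dx^2+\wt V+k_*^2.
\]
These operators have the same nonzero spectrum.
The second has no kernel, because $1/f \notin L^2$.
Thus $-\dx^2+\wt V \ge 0$.

We apply \eqref{Gardner} to $\wt V$ with $\sigma=\min(1,c_*/2)$.
By \eqref{extremal}, $\sigma t-b(t) \to \infty$ as $t \to -\infty$.
Then \eqref{wright} and \eqref{wleft} show that $\int\varphi w^2 \to 0$ as $t \to -\infty$.
Since this quantity is nonincreasing, $w=0$ and $\wt V=0$.
Hence $p_x=p^2-k_*^2$.
As $f \in L^2$, we get $p(0,x)=-k_*\tanh k_*(x-x_*)$, and $-3V(0)$ is a translate of $Q_{0,c_*}$.

A further fixed dilation makes $c_*=1$.
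Then (i) follows from \eqref{scale}, and (iii) holds along a subsequence after a translation.
In (ii), if $b_{U_n}(0)$ has a bounded subsequence, we use the definition of $c_*$.
Otherwise $U_n(0) \to 0$ in $Y$, by \eqref{tail} and Lemma \ref{lem:apriori}.
\end{proof}

\section{Modulated waves} \label{S:mod}

Let $\eps$ be small, and let $u \in C(I;H^2)$ solve \eqref{Keps} with $F \in C(I;L^2)$ on $I=[t_0,t_1]$.
We consider decompositions
\begin{equation} \label{decomp}
u(t,x+y(t))=Q(x)+v(t,x), \quad Q=Q_{\eps,c(t)}, \quad \lr{v,Q}=\lr{v,Q'}=0.
\end{equation}
We have $\lr{Q,\dc Q} \sim 1$ for $(\eps,c)$ near $(0,1)$.
By the implicit function theorem, such a decomposition exists if a translate of $u(t_0)$ is close to $Q_{0,1}$ in $Y$.
It continues, with $c$ and $y$ of class $C^1$, while $\| v \|_Y$ and $|c-1|$ remain small.
Note that $v$ may be large far to the left.
We set
\begin{gather*}
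\alpha := \dot y-c, \quad P := \int Qv^2dx, \\
\mathcal{E}(I) := \int_I \Big( \| F \|_{H^{-1}}^2+[F,u]+[F,Q(\cdot-y)] \Big) dt.
\end{gather*}

\begin{prop} \label{prop:mod}
There exists $p_0>0$ such that the following holds.
If $\eps$, $\| v \|_Y$, $|c-1|$, and $\| F \|_{H^{-1}}$ are at most $p_0$ on $I$, then $|\dot y-1| \le \frac1{100}$,
\begin{equation} \label{modbound}
|\alpha| \lesssim P^{1/2}+\| F \|_{H^{-1}}, \quad |\dot c| \lesssim P+|\lr{F,Q(\cdot-y)}|,
\end{equation}
and
\begin{equation} \label{speed}
c(t_1)-c(t_0) \ge \frac1C \int_I P \, dt - C \big( \| v(t_0) \|_Y^2+\mathcal{E}(I) \big).
\end{equation}
The constants are absolute.
\end{prop}

\begin{proof}
We work in the moving frame, where
\begin{equation} \label{veq}
v_t=\dx(L_\eps v+\dot yv-2Qv-v^2)+\alpha Q'-\dot c \, \dc Q+F.
\end{equation}
The operator $L_\eps+c-2Q$ annihilates $Q'$ and maps $Q''$ to $2(Q')^2$.
Differentiating the orthogonality conditions, we therefore obtain
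\begin{align}
\dot c \, \lr{Q-v,\dc Q} &= \int Q'v^2+\lr{F,Q}, \label{cdot} \\
\alpha \big( \| Q' \|^2-\lr{v,Q''} \big) &= 2\lr{v,(Q')^2}-\lr{v^2,Q''}-\dot c\lr{v,\dc Q'}-\lr{F,Q'}. \notag
\end{align}
These identities imply \eqref{modbound} and the bound on $\dot y$.
We may also assume $|\kappa-1| \le \frac1{100}$.

Let $X$ be large and $\chi=1-\Theta(x-X+1)$.
Thus $\chi=1$ for $x \le X$ and $\chi=0$ for $x \ge X+1$.
Let $W=e^{3x/4}$ for $x \le X+1$.
We continue $W$ so that $g=W'/W$ decreases smoothly from $\frac34$ to $-\frac14$ on $[X+1,X+21]$, with $|g'| \le \frac1{10}$, and is constant afterwards.
Define
\[
z_1 := e^{\vr x}\chi v, \quad z_2 := Wv, \quad \Sigma^2 := \| z_1 \|^2+\| z_2 \|^2+P.
\]
Below, $\eta$ denotes a quantity which can be made arbitrarily small by taking first $X$ large and then $p_0$ small.
Constants are independent of $X$ unless indicated.

The modulation equations give
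\begin{equation} \label{mod2}
|\alpha|+|\dot c| \lesssim \| z_1 \|+\eta\Sigma+\| F \|_{H^{-1}}.
\end{equation}
Since $2\vr>\kappa+\frac1{20}$, the Cauchy-Schwarz inequality gives
\begin{equation} \label{quad}
\int_{-\infty}^{X+1} e^{\vr x}v^2 \le C_X\| v \|_YP^{1/2} \le \eta\Sigma.
\end{equation}
This is where $\vr>\frac12$ is needed.

First, we estimate $z_1$.
By \eqref{veq}, $\dt z_1-\Ac_\eps z_1-f \in \Nc_\eps$ for some $f$ with
\[
\| (1+L_\eps)^{-1}f \| \le \eta\Sigma+C_X\| F \|_{H^{-1}}.
\]
Indeed, the commutator with $\chi$ contributes $O(\| e^{\vr x}v \|_{L^2(X,X+1)})=O(e^{-X/5}\| z_2 \|)$.
The term $\dx(v^2)$ is controlled by \eqref{quad} and $L^1 \subset H^{-1}$.
Replacing $\dot y$ and $c$ by $1$ in the linear part costs $O(p_0\Sigma)$.
The modulation terms lie within $O((p_0+e^{-X/3})(|\alpha|+|\dot c|))$ of $\Nc_\eps$.

By \eqref{decomp}, the inner products of $z_1$ with $e^{-\vr x}Q_{\eps,1}$ and $e^{-\vr x}Q_{\eps,1}'$ are $O(\eta\Sigma)$.
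These two functionals are uniformly independent on $\Nc_\eps$.
Hence $\| z_1 \| \lesssim \dist(z_1,\Nc_\eps)+\eta\Sigma$.
With $\mathcal{E}_0=\| v(t_0) \|_Y^2+\mathcal{E}(I)$, Lemma \ref{lem:lin} yields
\begin{equation} \label{z1}
\int_I \| z_1 \|^2 \le \eta \int_I \Sigma^2+C_X\mathcal{E}_0.
\end{equation}

Second, we estimate $z_2$.
With the bounded weight $\varphi=\int_{-\infty}^xW^2$, we compute
\begin{align*}
\frac{d}{dt} \int \varphi v^2 \le {} & -3\| \dx z_2 \|^2-\int (\dot y-g^2+g')z_2^2+C\eps^2\| z_2 \|_{H^1}^2+\frac43 \int W^2v^3 \\
& +2 \int (\varphi'Q-\varphi Q')v^2+2\lr{\alpha Q'-\dot c \, \dc Q+F,\varphi v}.
\end{align*}
Here $\dot y-g^2+g' \ge \frac14$.
The cubic term is $O(p_0\| z_2 \|_{H^1}^2)$ on $x>0$.
On $x<0$, it is $O(\eta\| z_2 \|_{L^\infty}\Sigma)$ by \eqref{quad}.
For $x \le X$ we have $\varphi \sim \varphi' = e^{3x/2}$.
For $x \ge X$ we have $\varphi+\varphi' \lesssim e^{3X/2}$ and $W^2 \sim e^{3X/2-(x-X)/2}$.
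Consequently,
\[
\int (\varphi+\varphi')Qv^2+\Big( \int \varphi\lr{x}Q|v| \Big)^2 \lesssim \| z_1 \|^2+\eta\| z_2 \|^2.
\]
We integrate in time and use \eqref{mod2} and \eqref{z1}.
After absorbing small terms, we find
\begin{equation} \label{z2}
\int_I \big( \| z_1 \|^2+\| z_2 \|^2 \big) \le \eta \int_I P+C_X\mathcal{E}_0.
\end{equation}

Finally, by Lemma \ref{lem:Q}, $Q' \ge \frac12Q$ to the left of a fixed point.
To the right of that point, $|Q'|+Q \lesssim W^2$.
Hence \eqref{cdot} implies
\[
\dot c \ge C^{-1}P-C\| z_2 \|^2-C|\lr{F,Q}|.
\]
Together with \eqref{z2}, this proves \eqref{speed}.
\end{proof}

\section{Proof of the main theorem} \label{S:proof}

We say that a solution $u$ to \eqref{Kaw} \emph{splits off $J$ waves} if there exist $C^1$ functions $c_i(t)$ and $y_i(t)$, $1 \le i \le J$, defined for large $t$, with the following properties.
We have $c_i(t) \to c_i \in (0,c_0)$, $\dot y_i \to c_i$, and $y_i-y_{i+1} \to \infty$.
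Moreover, with
\[
R_i := Q_{c_i(t)}(\cdot-y_i(t)), \quad R := \sum_{i=1}^J R_i, \quad w := u-R,
\]
the following hold.
\begin{enumerate}
\item[(a)] $\| w \|^2+\sum_i \| R_i \|^2=\| u_0 \|^2$.
\item[(b)] If $J \ge 1$, then $\mu_w(t,y_J(t)-X) \to 0$ for every $X$.
\item[(c)] $w$ solves \eqref{Keps} with $\eps=1$ and $F=-2\dx(Rw)+f$, where the function
\[
g(t) := \int \big( Rw^2+R^{-1}f^2 \big) dx
\]
is integrable and tends to zero.
\end{enumerate}
Every solution splits off $J=0$ waves, with $f=0$ and $g=0$.
Since $|R_x| \lesssim R$, property (c) implies
\begin{equation} \label{forcing}
\| F \|_{H^{-1}}^2+[F,w] \lesssim g, \quad [F,Q] \lesssim g+\int RQ^2
\end{equation}
for any translate $Q$ of a solitary wave.

\begin{prop} \label{prop:next}
There exists $m_2>0$ such that the following holds.
Suppose that $\| u_0 \| \le m_2$, that $u$ splits off $J$ waves, and that $\limsup_{t \to \infty} \mu_w(t,3\beta t)>0$ for some $\beta \in (0,1]$.
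Then $u$ splits off $J+1$ waves, the first $J$ being unchanged.
\end{prop}

\begin{proof}
Otherwise, there is a sequence of counterexamples $u_n$ with masses tending to zero.
Their remainders are denoted by $w_n$, or by $w$ when $n$ is fixed.
The numbers $J$ and $\beta$ may depend on $n$.

\emph{Step 1: limit solutions.}
Fix a large $n$.
Let $\Omega_n$ be the set of nonzero locally uniform limits $U$ of sequences $w(t_j+\cdot,x_j+\cdot)$ such that $t_j \to \infty$, $\ab_U(0)<\infty$, and
\begin{equation} \label{tight}
\lim_{X \to \infty} \limsup_{j \to \infty} \mu_w(t_j,x_j+X)=0.
\end{equation}
By (a) and \eqref{forcing}, each $U$ is an $H^2$ solution to \eqref{Kaw} with $\| U \| \le \| u_n \|$.
By \eqref{mass} with a wide cutoff, \eqref{tight} persists at the times $t_j+t$.
Thus the convergence holds in $Y$ for every $t$.
By Lemma \ref{lem:front} (ii), $\ab_U$ is finite at all times.
Hence $\Omega_n$ is translation invariant.

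Choose $0<\delta \le \delta_\beta$ with $\delta^2<\limsup \mu_w(t,3\beta t)$.
By (a), the point $q(t)=\sup\{ x \colon \mu_w(t,x) \ge \delta^2 \}$ is defined and locally bounded for $t \ge T$, with $T$ large.
The function $q(t)-2\beta t$ is unbounded above.
So there are $t_j \to \infty$ at which it is positive and within $1$ of its supremum over $[T,t_j]$.

We apply Lemma \ref{lem:mono} with $\sigma=\beta$ and the line $y(t)=q(t_j)+1+2\beta(t-t_j)$.
Letting $j \to \infty$ and then $t_0 \to \infty$, we get
\[
\limsup_{j \to \infty} \mu_w(t_j+t,q(t_j)+1+2\beta t+x) \lesssim_n e^{-\gamma x} \quad (t \le 0,\ x \ge 0).
\]
With $x_j=q(t_j)$, we obtain a limit $U \in \Omega_n$ with $\mu_U(0,0)=\delta^2$ and $\ab_U(t) \le 2\beta t+C_n$ for $t \le 0$.

Proposition \ref{prop:limit} now applies.
We pass to its subsequence and dilate all functions by $\eps_n$.
Let $U_n$ be the sequence in part (iii), and let $(t_j,x_j)$ be points defining $U_n$.
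We write $o_n(1)$ for quantities tending to zero as $n \to \infty$, and $o_j(1)$ for those tending to zero as $j \to \infty$ with $n$ fixed.

\emph{Step 2: following the leading wave.}
Fix $p \le \min(p_0,\frac12\delta_{1/3})$.
For large $n$, and then large $j$, the function $w$ has a decomposition \eqref{decomp} starting at $t_j$, with
\[
\| v(t_j) \|_Y+|c(t_j)-1|+|y(t_j)-x_j| \le o_n(1).
\]
Let $I_j=[t_j,t_j')$ be the maximal interval on which $\| v \|_Y<p$ and $|c-1|<p$.
Writing $Q$ also for $Q_{\eps_n,c(t)}(\cdot-y(t))$, we claim that
\begin{equation} \label{interaction}
\sup_{I_j} \int RQ^2dx+\int_{I_j} \int RQ^2dxdt=o_j(1).
\end{equation}
On $I_j$, the mass of $w$ in $|x-y| \le 1$ is $\gtrsim 1$.
So (b) gives $\inf_{I_j}(y_i-y) \to \infty$ for each $i \le J$.
If the dilated speed $c_i$ is at least $\frac32$, then $\dot y_i-\dot y \ge \frac14$, and $\int R_iQ^2$ is exponentially small in $y_i-y$.
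If $c_i<\frac32$, the decay rate $\kappa_i(t)$ of $R_i$ is at most $\frac75$, which is less than that of $Q^2$.
In this case
\[
\int R_iQ^2 \lesssim_n e^{-\kappa_i(t)(y_i-y)} \lesssim_n \int R_iw^2 \lesssim_n g.
\]
This proves \eqref{interaction}.

By \eqref{forcing}, $\mathcal{E}(I_j)=o_j(1)$.
Thus \eqref{speed} yields
\begin{equation} \label{clower}
c(t) \ge 1-o_n(1)-o_j(1) \quad \text{on } I_j.
\end{equation}
We also apply Lemma \ref{lem:mono} with $\sigma=\frac13$, so that $\gamma/2>\frac1{20}$, to a fixed translate of the curve $y(t)$.
For $t \in I_j$ and $x \ge 0$, it gives
\begin{equation} \label{right}
\mu_w(t,y(t)+x) \lesssim e^{-\gamma x}+\int \phi \Big( \xi-x-\frac{t-t_j}{3} \Big) w(t_j,y(t_j)+\xi)^2d\xi+o_j(1),
\end{equation}
with an absolute constant.
The integral is $O(e^{-\gamma x}+\| v(t_j) \|_Y^2)$.
By \eqref{tight}, it also tends to zero as $x+t-t_j \to \infty$, uniformly in $j$.

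\emph{Step 3: some $I_j$ is unbounded.}
Suppose that $t_j'<\infty$ for all large $n$ and all large $j$.
For fixed $n$, let $U_n'$ be a subsequential limit of $w(t_j'+\cdot,y(t_j')+\cdot)$.
It is nonzero, and \eqref{tight} holds for these points by \eqref{right}.
We claim that
\begin{equation} \label{frontbound}
\ab_{U_n'}(0) \le C \quad \text{uniformly in } n.
\end{equation}

If $t_j'-t_j \to \infty$, then \eqref{right} gives $\mu_{U_n'}(t,x) \lesssim e^{-\gamma x}$ for $t \le 0$ and $x \ge 0$.
This implies \eqref{frontbound}.

Otherwise, we may assume that $t_j'-t_j \to T<\infty$ and $y(t_j+t)-x_j \to \wt y(t)$.
Then $U_n'=U_n(T+\cdot,\wt y(T)+\cdot)$, and
\[
\mu_{U_n}(t,\wt y(t)+x) \lesssim e^{-\gamma x}+o_n(1) \quad (0 \le t \le T,\ x \ge 0).
\]
Choose a large $X_1$, independent of $n$, with $\ab_{U_n}(0) \le \wt y(0)+X_1$.
Suppose that $\ab_{U_n}(l) \le \wt y(l)+X_1$ for an integer $0 \le l \le T-1$.
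We use Lemma \ref{lem:front} (i) on $[l,l+1]$, with origin $\wt y(l)+X_1$ and $\eta=\frac12$.
Its first hypothesis holds for large $X_1$ and $n$, by the last display.
Its second hypothesis follows from \eqref{tail} and Proposition \ref{prop:limit} (i).
Hence
\[
\ab_{U_n}(l+1) \le \wt y(l)+X_1+\tfrac12 \le \wt y(l+1)+X_1.
\]
Induction, and Proposition \ref{prop:limit} (i) on the last fraction of $[0,T]$, prove \eqref{frontbound}.

Thus $U_n' \in \Omega_n$, and Proposition \ref{prop:limit} (ii) applies to $U_n'$.
By \eqref{clower} and the definition of $t_j'$, the limit has the form $U_\infty=Q_{0,c}+v$, where
\[
c \ge 1, \quad \lr{v,Q_{0,c}}=0, \quad \max(\| v \|_Y,|c-1|)=p.
\]
Let $\psi=\sech(\sqrt c x/2)$.
Then $(-\dx^2-\frac13Q_{0,c})\psi=-\frac c4\psi$, and $\psi^2$ is a multiple of $Q_{0,c}$.
Hence
\[
\big\langle (-\dx^2-\tfrac13U_\infty)\psi,\psi \big\rangle=-\tfrac c4\| \psi \|^2.
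\]
Since $-\dx^2-\frac13U_\infty \ge -\frac14$, we have $c=1$, and $\psi$ is a ground state of this operator.
Subtracting the two eigenvalue equations gives $v\psi=0$.
This contradicts $p>0$.

\emph{Step 4: the new wave.}
We have found $n$ and $j$, as large as we like, with $t_j'=\infty$.
By \eqref{speed} and \eqref{modbound}, the functions $P$, $\alpha^2$, and $\dot c$ are integrable.
Hence $c(t)$ has a positive limit.
Since $v$ is bounded in $H^2$ and $v_t$ is bounded in $H^{-3}$, $P$ is uniformly continuous.
Thus $P$, $\alpha$, and $\dot c$ tend to zero.

Lemma \ref{lem:mono}, started at an arbitrarily late time, gives
\[
\limsup_{t \to \infty} \mu_w(t,y(t)+x) \lesssim e^{-\gamma x}.
\]
Together with $P \to 0$, this proves (b) for the new remainder $w-Q$.
The old property (b) gives $y_J-y \to \infty$ if $J \ge 1$.
Property (a) follows from $\lr{v,Q}=0$.
By \eqref{veq}, the new remainder satisfies the equation in (c) with $R+Q$ in place of $R$ and with
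\[
f-2\dx(RQ)+\alpha Q'-\dot c \, \dc Q
\]
in place of $f$.
By Lemma \ref{lem:Q}, the new function $g$ is $O(g+\int RQ^2+P+\alpha^2+\dot c^2)$.
This is integrable and tends to zero, by the above and the proof of \eqref{interaction}.
Undoing the dilation, we see that $u_n$ splits off $J+1$ waves, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $m_0=\min(m_1,m_2)$.
Starting from $J=0$, we apply Proposition \ref{prop:next} as long as possible, and let $N$ be the number of waves obtained.
The speeds are nonincreasing because $y_j-y_{j+1} \to \infty$.
Property (a) gives the bound on their masses.
At stage $J$, we have $\| u_J-w \|_{H^2} \to 0$.
Since the waves separate and $\| Q_c \|_{H^2} \lesssim \| Q_c \|$, the quantity $\limsup_t \| u_J \|_{H^2}$ is bounded uniformly in $J$.
By interpolation, it suffices to prove \eqref{resolution} with the norms of $L^\infty(\R)$ and $L^2(x>\beta t)$.

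If $N<\infty$, then $u_N \to 0$ in $L^2(x>\beta t)$, and hence in $L^\infty(x>\beta t)$, for every $\beta>0$.
For small $\beta$, the $N$ waves tend to zero uniformly on $x \le \beta t$.
Theorem \ref{thm2} then gives $\| u_N(t) \|_{L^\infty} \to 0$.

If $N=\infty$, then $\sum c_j^{3/2}<\infty$, so $c_j \to 0$.
By (b), $u_J \to 0$ in $L^2 \cap L^\infty(x>2c_Jt)$.
On $x \le 2c_Jt$, only waves with $c_j \le 2c_J$ contribute in the limit.
They separate from one another and have height $O(c_J)$.
Therefore
\[
\limsup_{t \to \infty} \| u_J(t) \|_{L^\infty} \le \limsup_{t \to \infty} \sup_{x \le 2c_Jt} |u(t,x)|+Cc_J.
\]
By Theorem \ref{thm2}, the right side tends to zero as $J \to \infty$.
\end{proof}

\end{document}
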